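\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Optimal H\"older exponents]{Optimal H\"older exponents for complex Monge-Amp\`ere equations with measures on real submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension $n$ and let $\mu$ be a probability measure with an $L^p$ density, $p>1$, on a generic real submanifold $K$ of $X$. The complex Monge-Amp\`ere equation with right-hand side $\mu$ has a H\"older continuous solution, by work of Ko{\l}odziej when $K=X$ and of Vu in positive codimension. We determine the critical H\"older exponent. If $q$ is conjugate to $p$, it equals $\min\{1,2/(nq)\}$ for $K=X$ and $1/(nq)$ in every positive codimension. The regularity follows from a sharp form of the H\"older subsolution theorem. The examples showing optimality are obtained by means of analytic discs partly attached to $K$.
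\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020}: 32W20, 32U15, 32V40.

\tableofcontents

\section{Introduction}

This paper determines how regular the solution of a complex Monge-Amp\`ere equation must be when its right-hand side has an $L^p$ density on a real submanifold. We start with the most familiar case, in which the submanifold is the whole space, since the answer was not known even there.

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$ with $\int_X\omega^n=1$. Write $\omega_v:=\omega+dd^cv$ for an $\omega$-plurisubharmonic ($\omega$-p.s.h.) function $v$. Given a probability measure $\mu$, we consider the equation
\begin{equation}\label{MA}
\omega_u^n=\mu
\end{equation}
for a bounded $\omega$-p.s.h. function $u$. When a solution exists, it is unique up to an additive constant. Throughout the paper, $1<p\le\infty$ and $1/p+1/q=1$.

Suppose that $\mu=f\omega^n$ with $f\in L^p$. Ko{\l}odziej \cite{Ko} proved that $u$ is H\"older continuous. Demailly, Dinew, Guedj, Hiep, Ko{\l}odziej and Zeriahi \cite{DDGHKZ} showed that every exponent below $2/(nq+1)$ is admissible. Examples of Pli\'s \cite{Pl} and of Guedj, Ko{\l}odziej and Zeriahi \cite{GKZ} rule out exponents above $2/(nq)$. To our knowledge, the gap between these numbers has remained open. Our first result closes it.

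\begin{theorem}\label{thm1}
If $\mu=f\omega^n$ with $f\in L^p(X)$, then the solution of \eqref{MA} is of class $\Cc^\alpha$ for every $\alpha<\min\{1,2/(nq)\}$.
\end{theorem}

On a surface, for instance, a bounded density gives every exponent below $1$, instead of $2/3$.

We turn to measures on submanifolds. A real submanifold $K$ of $X$, not necessarily closed, is \emph{generic} if $T_xK+iT_xK=T_xX$ for all $x\in K$. Its codimension $m$ is then at most $n$. Denote by $\vol_K$ its Riemannian volume. H\"older continuity of $u$ was proved by Hiep \cite{Hi} for measures on hypersurfaces. Answering a question of Dinh and Nguyen \cite{DN}, Vu \cite{Vu2} proved it for $L^p$ densities on any generic $\Cc^3$ submanifold, with any exponent below $2/(3m(n+1)q)$. It turns out that no loss with the codimension is necessary.

\begin{theorem}\label{thm2}
Let $K$ be a generic $\Cc^2$ submanifold of $X$. Let $\mu=f\vol_K+f_0\,\omega^n$, where $f\in L^p(K)$ has compact support, $f_0\in L^p(X)$ and $f,f_0\ge0$. Then the solution of \eqref{MA} is of class $\Cc^\alpha$ for every $\alpha<1/(nq)$.
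\end{theorem}

The value $1/(nq)$ cannot be improved, whatever the manifold and the codimension.

\begin{theorem}\label{thm3}
Let $1/(nq)<\alpha\le1$.

$(i)$ For each $1\le m\le n$, the manifold $X$ contains a smooth compact generic submanifold $K$ of codimension $m$, independent of $p$ and $\alpha$, with the following property. For some $f\in L^p(K)$, the solution of \eqref{MA} with $\mu=f\vol_K$ is not of class $\Cc^\alpha$. When $m=1$, one can take any smooth compact hypersurface which is a real hyperplane in some holomorphic chart.

$(ii)$ For every smooth generic submanifold $K$ of real dimension $n$, there are $f\in L^p(K)$ with compact support and $f_0\in L^\infty(X)$ such that the solution of \eqref{MA} with $\mu=f\vol_K+f_0\,\omega^n$ is not of class $\Cc^\alpha$.
\end{theorem}

Theorems \ref{thm1} and \ref{thm2} are the cases $s=2$ and $s=1$ of a general statement. For $1<s\le2$ we write $\Cc^s$ for $\Cc^{1,s-1}$, and H\"older functions of exponent $1$ are Lipschitz functions.

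\begin{theorem}\label{thm4}
Let $0<s\le2$.

$(i)$ Let $\psi$ be an $\omega$-p.s.h. function of H\"older class $\Cc^s$ and let $\mu=f\omega_\psi^n$ with $f\in L^p(\omega_\psi^n)$. Then the solution of \eqref{MA} is of class $\Cc^\alpha$ for every $\alpha<\min\{1,s/(nq)\}$.

$(ii)$ There is such a function $\psi$ for which, whenever $s/(nq)<\alpha\le1$, some $f\in L^p(\omega_\psi^n)$ gives a solution that is not of class $\Cc^\alpha$.
\end{theorem}

In the setting of $(i)$, the existence of some H\"older exponent is a theorem of \cite{DDGHKZ}, which we use; see also \cite{DN}. The exponent in those works comes from an induction with a loss at each factor $\omega_\psi$. Theorem \ref{thm4} applies in particular to the equilibrium measures studied in \cite{Vu1}. Their potentials are of class $\Cc^{a/2}$ when the weight is $\Cc^a$, $0<a<1$, and the set is a generic submanifold with corners. For $L^p$ densities with respect to these measures we obtain every exponent below $a/(2nq)$. We do not decide what happens at the critical exponents themselves.

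Our examples use the method by which Vu \cite{Vu1} studied Fekete points: restrict a p.s.h. function to analytic discs partly attached to $K$ and argue in dimension one. The discs bound a p.s.h. function from above near $K$, as in \cite{Vu1,SZ}, and hence bound the density of its Monge-Amp\`ere measure on $K$. Applied in very thin boxes, this bound gives Theorem \ref{thm3}. As in \cite{Pl,GKZ}, the bad behavior of the solution is concentrated near complex hyperplanes.

In a model case, the estimate behind Theorem \ref{thm4} can be read in terms of discs. For $K=\R^n$, the complexified real lines parallel to the first axis are attached to $K$, and they sweep out the current $\bigwedge_{j\ge2}dd^c|\Im z_j|$. The Riesz mass of $u$ on these discs is thus a mixed Monge-Amp\`ere mass, and the comparison principle bounds it by $\mu$ on the set where $u$ oscillates most. In general we let $\omega_\psi^{n-1}$ play the role of this current. Earlier proofs estimate the set of large oscillation through the total mass of $\omega_u$. Using only the mass carried by that set is what replaces $nq+1$ by $nq$.

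Section \ref{sec2} derives the regularity statements from the existence of certain barrier functions, which are constructed in Section \ref{sec3}. Section \ref{sec4} contains the analytic discs and the examples.

\section{H\"older exponent of solutions}\label{sec2}

We write $\lesssim$ for an inequality up to a constant independent of the small parameters. The following three facts of Bedford-Taylor theory can be found in \cite{GZ}. If $v,v'$ are bounded $\omega$-p.s.h. functions, the comparison principle, applied to one factor at a time, gives
\begin{equation}\label{comp}
\int_{\{v<v'\}}\omega_v^{n-j}\wedge\omega_{v'}^j\le\int_{\{v<v'\}}\omega_v^n\qquad(0\le j\le n).
\end{equation}
If $v\le v'$ are locally bounded p.s.h. functions, Demailly's inequality for a maximum gives
\begin{equation}\label{contact}
\mathbf 1_{\{v=v'\}}(dd^cv)^n\le(dd^cv')^n.
\end{equation}
Finally, let $w:X\to\R\cup\{+\infty\}$ be lower semi-continuous and let $P(w)$ be the supremum of the $\omega$-p.s.h. functions below $w$. If $P(w)$ is bounded and its upper semi-continuous regularization is below $w$, as happens for continuous $w$, then $P(w)$ is $\omega$-p.s.h. and $\omega_{P(w)}^n$ is carried by $\{P(w)=w\}$. We also need the following result.

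\begin{theorem}[{\cite[Th. B]{DDGHKZ}}]\label{thmB}
If $\psi$ is a H\"older continuous $\omega$-p.s.h. function and $\mu=f\omega_\psi^n$ is a probability measure with $f\in L^p(\omega_\psi^n)$, then \eqref{MA} has a H\"older continuous solution.
\end{theorem}

Fix finitely many coordinate balls $W_i''\Subset W_i'\Subset W_i$ such that the $W_i''$ cover $X$ and $\omega=dd^cg_i$ near $\overline W_i$. Fix smooth functions $\theta_i:X\to[0,1]$ which vanish on $W_i''$ and equal $1$ outside a compact subset of $W_i'$. The next lemma turns local p.s.h. functions into global ones.

\begin{lemma}\label{insert}
Let $W'\Subset W$ be open subsets of a chart and let $\Gamma>0$. There is $\eta>0$ such that for every p.s.h. function $\varphi$ on $W$ with $|\varphi|\le\Gamma$, there is a function $v$ on $X$ with $|v|\le1$, $\omega_v\ge\omega/2$ on $X$ and $\omega_v\ge\omega/2+\eta\,dd^c\varphi$ on $W'$. If $\varphi$ is of class $\Cc^s$, so is $v$.
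\end{lemma}

\begin{proof}
Let $\theta:X\to[0,1]$ be smooth, equal to $0$ on $W'$ and to $1$ outside a compact subset of $W$. Let $\widetilde\max$ be a regularized maximum which is the usual one when its arguments differ by at least $1$. For small $\eta$, the function $v:=\eta\,\widetilde\max\{\varphi-(2\Gamma+2)\theta,\,-\Gamma-1\}$, extended by a constant, has the required properties.
\end{proof}

Let $u$ be a H\"older continuous $\omega$-p.s.h. function and $\mu:=\omega_u^n$. Let $b>0$ be the supremum of the $\beta\in(0,1)$ such that $u\in\Cc^\beta$. Assume $b<1$, since otherwise there is nothing to prove. With $B(x,r)$ denoting geodesic balls, put
$$\lambda(x,r):=r^{2-2n}\int_{B(x,r)}\omega_u\wedge\omega^{n-1},\qquad S(r,\epsilon):=\{x\in X:\lambda(x,r)\ge r^{b+\epsilon}\}.$$
If a measure on $\R^{2n}$ with compact support gives mass $O(r^{2n-2+\gamma})$ to all balls of radius $r$, with $0<\gamma<1$, then its Newtonian (or logarithmic) potential is of class $\Cc^\gamma$. By the definition of $b$, it follows that
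\begin{equation}\label{nonempty}
\text{for every $\epsilon>0$, the set $S(r,\epsilon)$ is nonempty for some sequence $r\to0$.}
\end{equation}
We shall repeatedly enlarge the two parameters slightly. Put
$$A:=\frac3{1-b},\qquad r_+:=r^{1-A\epsilon},\qquad\epsilon_+:=4A\epsilon,\qquad S:=S(r,\epsilon),\qquad S_+:=S(r_+,\epsilon_+).$$
The set $S_{++}$ is obtained by applying this operation twice. The main tool is the following proposition, proved in Section \ref{sec3}.

\begin{proposition}\label{barrier}
Let $\Gamma>0$ and let $\epsilon>0$ be small enough. For every small enough $r$, there is a continuous $\omega$-p.s.h. function $U$ such that, with $E:=\{U\ge u\}$:

$(i)$ $U\le u+r^{b-2\epsilon}$ on $X$, and $U\ge u+r^{b+2\epsilon}$ on $B(x,r)$ for every $x\in S$;

$(ii)$ $E\subset S_+$;

$(iii)$ for $0\le j\le n$ and every $\omega$-p.s.h. function $v$ with $|v|\le\Gamma$,
$$\int_E\omega_u^{n-j}\wedge\omega_v^j\le r^{-j(b+2\epsilon)}\mu(S_+).$$
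\end{proposition}

We first use it to estimate the mass given to $S$ by a regularization of $\psi$.

\begin{lemma}\label{psir}
Let $\psi$ be $\omega$-p.s.h. of class $\Cc^s$, $0<s\le2$. For small $r$ there is an $\omega$-p.s.h. function $\psi_r$ with $0\le\psi_r-\psi\lesssim r^s$ such that, for each small $\epsilon$ and all small enough $r$,
$$\int_S\omega_{\psi_r}^n\lesssim r^{s-nb-2n\epsilon}\mu(S_+).$$
\end{lemma}

\begin{proof}
Let $k$ be a smooth radial probability density on $\C^n$, supported in the unit ball and positive on $\{|z|\le1/2\}$. Let $\varphi_{i,r}$ be the convolution of $\psi+g_i$ with $r^{-2n}k(\cdot/r)$, and put $\vartheta_{i,r}:=dd^c(\varphi_{i,r}+|z|^2)$. On a fixed neighborhood of $\overline{W_i'}$ we have
\begin{equation}\label{moll}
0\le\varphi_{i,r}-\psi-g_i\le C_0r^s,\qquad\omega\lesssim\vartheta_{i,r}\lesssim r^{s-2}\omega
\end{equation}
for some constant $C_0$. Comparing convolution kernels, we also find a constant $L$ such that, as Hermitian matrices,
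\begin{equation}\label{harnack}
\vartheta_{i,r}(y)\lesssim\vartheta_{i,Lr}(y')\quad\text{whenever }\dist(y,y')\le3r.
\end{equation}

Put $w_i:=\varphi_{i,r}-g_i+2C_0r^s\theta_i$ on $W_i'$, and let $w(x)$ be the minimum of the $w_i(x)$ over the indices with $x\in W_i'$. By \eqref{moll}, $w_i$ does not realize this minimum near $\partial W_i'$. Hence $w$ is continuous, and $\psi\le w\le\psi+C_0r^s$. Define $\psi_r:=P(w)$, so that $\psi\le\psi_r\le\psi+C_0r^s$. The measure $\omega_{\psi_r}^n$ is carried by the union of the sets $\{\psi_r=w_i\}$. Apply \eqref{contact} to $\psi_r+g_i+C|z|^2\le w_i+g_i+C|z|^2$, with $C$ a large constant. We get
\begin{equation}\label{sumi}
\omega_{\psi_r}^n\lesssim\sum_i\mathbf 1_{W_i'}\,\vartheta_{i,r}^n.
\end{equation}

Fix $i$ and $x\in S\cap W_i'$. The eigenvalues of $\vartheta_{i,Lr}$ are $\lesssim r^{s-2}$. So at every point of $B(x,r)$, by \eqref{harnack},
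$$\vartheta_{i,Lr}^{n-1}\gtrsim r^{2-s}(\det\vartheta_{i,Lr})\,\omega^{n-1}\gtrsim r^{2-s-2n}\Big(\int_{B(x,2r)}\vartheta_{i,r}^n\Big)\omega^{n-1}.$$
Multiply by $\omega_u$ and integrate over $B(x,r)$. Since $\lambda(x,r)\ge r^{b+\epsilon}$, this gives
$$\int_{B(x,2r)}\vartheta_{i,r}^n\lesssim r^{s-b-\epsilon}\int_{B(x,r)}\omega_u\wedge\vartheta_{i,Lr}^{n-1}.$$
We sum over a maximal $2r$-separated set of points $x\in S\cap W_i'$. The balls $B(x,2r)$ cover $S\cap W_i'$. The balls $B(x,r)$ are disjoint and lie in the set $E$ of Proposition \ref{barrier}. By Lemma \ref{insert}, $\vartheta_{i,Lr}\lesssim\omega_v$ on these balls for some $\omega$-p.s.h. function $v$ with $|v|\le1$. Proposition \ref{barrier}$(iii)$ with $j=n-1$ yields
$$\int_{S\cap W_i'}\vartheta_{i,r}^n\lesssim r^{s-b-\epsilon-(n-1)(b+2\epsilon)}\mu(S_+).$$
The lemma now follows from \eqref{sumi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}$(i)$]
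Put $\nu:=\omega_\psi^n$. By Theorem \ref{thmB}, $u$ is H\"older continuous, so the above notation applies. Define
$$\kappa(\mu,\epsilon):=\liminf_{r\to0}\frac{\log\mu(S(r,\epsilon))}{\log r}\in[0,+\infty],\qquad\kappa(\mu):=\lim_{\epsilon\to0}\kappa(\mu,\epsilon).$$
The limit exists by monotonicity. Define $\kappa(\nu)$ in the same way. We claim that
\begin{equation}\label{three}
\kappa(\nu)\le q\,\kappa(\mu),\qquad\kappa(\mu)\le nb,\qquad\kappa(\nu)\ge s-nb+\kappa(\mu).
\end{equation}
Granting this, both numbers are finite and $s-nb\le(q-1)\kappa(\mu)\le(q-1)nb$. Thus $b\ge s/(nq)$, which is the assertion.

The first inequality of \eqref{three} follows from H\"older's inequality $\mu(S)\le\|f\|_{L^p(\nu)}\nu(S)^{1/q}$.

For the second one, let $r$ be as in \eqref{nonempty} and take $x\in S$. Apply Lemma \ref{insert} to $|\log r|^{-1}\log\max\{|z-x|,r^2\}$ in a chart $W_i$ with $x\in W_i''$. We obtain $v$ with $|v|\le1$ and $\int_{B(x,r)}\omega_v^n\gtrsim|\log r|^{-n}$. Since $B(x,r)\subset E$, Proposition \ref{barrier}$(iii)$ with $j=n$ gives
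$$\mu(S_+)\gtrsim r^{n(b+2\epsilon)}|\log r|^{-n}.$$
Hence $(1-A\epsilon)\kappa(\mu,\epsilon_+)\le n(b+2\epsilon)$, and we let $\epsilon$ tend to $0$.

It remains to prove the third inequality. Let $U$ be given by Proposition \ref{barrier} with $\Gamma=\|\psi\|_\infty+1$. Put
$$F:=\max\{U,u\}-u,\qquad\Psi:=\psi_{r_+},\qquad\Theta:=\sum_{j=0}^{n-1}\omega_\psi^j\wedge\omega_\Psi^{n-1-j}.$$
Then $\nu=\omega_\Psi^n+dd^c(\psi-\Psi)\wedge\Theta$. By Proposition \ref{barrier}$(i)$ and an integration by parts,
\begin{equation}\label{ibp}
r^{b+2\epsilon}\nu(S)\le\int_XF\,d\nu=\int_XF\,\omega_\Psi^n+\int_X(\Psi-\psi)\big(\omega_u-\omega_{\max\{U,u\}}\big)\wedge\Theta.
\end{equation}
The function $F$ is at most $r^{b-2\epsilon}$ and vanishes outside $S_+$. By Lemma \ref{psir} for $(r_+,\epsilon_+)$, the first term on the right is $\lesssim r^{b-2\epsilon}\,r_+^{s-nb-2n\epsilon_+}\mu(S_{++})$.

In the second term, the current in parentheses vanishes on the open set $X\setminus E$, and $0\le\Psi-\psi\lesssim r_+^s$. With $v:=(\psi+\Psi)/2$, this term is therefore
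$$\lesssim r_+^s\int_E\omega_u\wedge\omega_v^{n-1}\le r_+^s\,r^{-(n-1)(b+2\epsilon)}\mu(S_+).$$
Inserting both bounds in \eqref{ibp}, we get
$$\nu(S)\lesssim r^{s-nb-C\epsilon}\big(\mu(S_+)+\mu(S_{++})\big),$$
where $C$ depends only on $n$ and $b$. Take logarithms, let $r\to0$ and then $\epsilon\to0$. This gives the last inequality of \eqref{three}.
\end{proof}

Theorem \ref{thm1} is the case $\psi=0$, $s=2$. For Theorem \ref{thm2} we need a computation which will be used again in Section \ref{sec4}.

\begin{lemma}\label{lip}
Let $w,\rho_1,\dots,\rho_m$ be real $\Cc^2$ functions near a closed ball of $\C^n$, with $\partial\rho_1\wedge\dots\wedge\partial\rho_m\ne0$. Put $K:=\{\rho_1=\dots=\rho_m=0\}$. For $\Gamma$ large, the function $\Phi:=w+\sum_j|\rho_j|+\Gamma|z|^2$ is p.s.h. in the ball, and
$$\vol_K\lesssim\mathbf 1_K(dd^c\Phi)^n\lesssim\vol_K.$$
The constants depend only on the ball, the $\Cc^2$ norms and a lower bound for $|\partial\rho_1\wedge\dots\wedge\partial\rho_m|$.
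\end{lemma}

\begin{proof}
Define $\Phi_\tau$ by replacing $|\rho_j|$ with $(\rho_j^2+\tau^2)^{1/2}$, and put $k_\tau(t):=\tau^2(t^2+\tau^2)^{-3/2}$. For $\Gamma$ large and uniformly in $\tau$, the form $dd^c\Phi_\tau$ is comparable to
$$dd^c|z|^2+\sum_jk_\tau(\rho_j)\,d\rho_j\wedge d^c\rho_j.$$
Hence $(dd^c\Phi_\tau)^n$ is comparable to $\prod_j(1+k_\tau(\rho_j))$ times Lebesgue measure. As $\tau\to0$, we have $\Phi_\tau\to\Phi$ uniformly, and $k_\tau(t)\,dt$ tends to twice the Dirac mass at $0$. Pass to the limit in real coordinates which include the $\rho_j$, and restrict to $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Cover $\supp f$ by finitely many balls to which Lemma \ref{lip} applies with $w=0$. Transfer the functions $\Phi$ to $X$ by Lemma \ref{insert}, and let $\psi$ be the average of the resulting functions. Then $\psi$ is Lipschitz, $\omega$-p.s.h., and
$$\omega_\psi^n\gtrsim\omega^n+\mathbf 1_{\supp f}\vol_K.$$
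Thus $\mu$ has an $L^p$ density with respect to $\omega_\psi^n$, and Theorem \ref{thm4}$(i)$ applies with $s=1$.
\end{proof}

\section{A family of barrier functions}\label{sec3}

We keep the notation of Section \ref{sec2} and put
$$M(x,r):=\sup_{B(x,r)}u-u(x).$$

\subsection{Oscillation and Riesz mass}

The quantities $M$ and $\lambda$ control each other in the following way.

\begin{lemma}\label{osc}
Suppose $u\in\Cc^\beta$ with $0<\beta<1$. There is $C_1\ge1$ such that for $0<C_1r\le R\le1/C_1$:

$(i)$ $M(y,R)\ge C_1^{-1}\lambda(x,r)\log\dfrac R{C_1r}-C_1R$ whenever $y\in B(x,r)$;

$(ii)$ $M(y,r)\le C_1\big(rR^{\beta-1}+R+|\log R|\,\lambda(y,R)\big)$ for every $y\in X$.
\end{lemma}

\begin{proof}
Choose $i$ with $y\in W_i''$ and put $\varphi:=u+g_i$. Let $h(\tau)$ be the mean of $\varphi$ on the Euclidean sphere of center $y$ and radius $\tau$. This is a convex increasing function of $\log\tau$. By the Lelong-Jensen formula, its derivative $\ell(\tau)$ with respect to $\log\tau$ satisfies
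$$C^{-1}\lambda(y,\tau/C)\le\ell(\tau)\le C\lambda(y,C\tau).$$
Here $C$ is a constant which also compares the Euclidean and geodesic distances.

If $y\in B(x,r)$, then $\ell(2Cr)\gtrsim\lambda(y,2r)\gtrsim\lambda(x,r)$. Therefore
$$M(y,R)+O(R)\ge h(R/C)-h(2Cr)\gtrsim\lambda(x,r)\log\frac R{2C^2r},$$
which gives $(i)$.

For $(ii)$, put $R':=R/C$. Let $\tilde\varphi\ge\varphi$ be the harmonic function on the Euclidean ball of center $y$ and radius $R'$ with the same boundary values as $\varphi$. Since $|\tilde\varphi-\varphi(y)|\lesssim R^\beta$, its gradient is $O(R^{\beta-1})$ on the ball of half the radius. Hence
$$M(y,r)\le O(r+rR^{\beta-1})+\tilde\varphi(y)-\varphi(y).$$
With $\tau:=(R')^{1/\beta}$, convexity gives
$$\tilde\varphi(y)-\varphi(y)=h(R')-\varphi(y)\le h(\tau)-\varphi(y)+\ell(R')\log(R'/\tau)\lesssim R+|\log R|\,\lambda(y,R).\qedhere$$
\end{proof}

\subsection{Construction of the barriers}

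The next lemma is an elementary substitute for the Demailly-Kiselman regularization used in \cite{BD,DDGHKZ}. The gluing by maxima goes back to Richberg; compare \cite{BK}.

\begin{lemma}\label{kis}
There is $C_2\ge1$ with the following property. For $0<\delta\le c\le1/C_2$, put
$$D(x):=\inf_{0<\tau\le\delta}\big\{M(x,\tau)+c\log(\delta/\tau)\big\}.$$
Then there is a continuous $\omega$-p.s.h. function $U_0$ with $|U_0-u-D|\le C_2c$.
\end{lemma}

\begin{proof}
Near $\overline{W_i'}$ define
$$U_i(z):=\inf_{0<\tau\le\delta}\Big\{\max_{|\zeta|\le\tau}(u+g_i)(z+\zeta)+c\log(\delta/\tau)\Big\}-g_i(z).$$
With $\tau=|e^t|$, the expression in braces is p.s.h. in $(z,t)$ and independent of $\Im t$. By Kiselman's minimum principle \cite{Ki}, $U_i+g_i$ is p.s.h. It is continuous because $u$ is bounded, so that small values of $\tau$ play no role.

Euclidean and geodesic balls are comparable, and dividing $\tau$ by a constant changes $c\log(\delta/\tau)$ by $O(c)$. Moreover $g_i$ varies by $O(\delta)=O(c)$ on these balls. Hence $|U_i-u-D|\le Cc$ for some constant $C$.

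Let $\tilde U(x)$ be the maximum of $U_i(x)-3Cc\,\theta_i(x)$ over the indices with $x\in W_i'$. The $i$-th function does not realize the maximum near $\partial W_i'$. So $\tilde U$ is continuous, $|\tilde U-u-D|\le Cc$, and $dd^c\tilde U\ge-(1+C'c)\omega$ for some constant $C'$. Since $u+D$ is uniformly bounded, $U_0:=\tilde U/(1+C'c)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{barrier}]
Take $\epsilon<b$ so small that $A\epsilon\le1/2$ and $b+2\epsilon\le1-A\epsilon$. We use Lemma \ref{osc} with $\beta:=b-\epsilon$. Fix $L$ such that $\log(L/C_1)-C_1\ge2C_2+3$, and put
$$c:=r^{b+\epsilon}/C_1,\qquad\delta:=Lr.$$
For small $r$ we have $\delta\le c$. Let $U_0$ be given by Lemma \ref{kis} and define $U:=U_0-(C_2+2)c$. Then
\begin{equation}\label{UD}
D-(2C_2+2)c\le U-u\le D-2c\le M(\cdot,\delta)-2c.
\end{equation}
In particular, $U$ is bounded independently of $r$, and $U-u\le r^{b-2\epsilon}$ for small $r$.

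Let $x\in S$ and $y\in B(x,r)$. We claim that for $0<\tau\le\delta$,
$$M(y,\tau)+c\log(\delta/\tau)\ge c\log(L/C_1)-C_1\delta.$$
This is clear if $\tau\le C_1r$, and follows from Lemma \ref{osc}$(i)$ otherwise. So $D(y)\ge(2C_2+3)c$, and \eqref{UD} gives $U(y)\ge u(y)+c$. This proves $(i)$.

We next show that
\begin{equation}\label{incl}
\{U>u-c\}\subset S_+,
\end{equation}
which contains $(ii)$. If $U(y)>u(y)-c$, then $M(y,Lr)>c$ by \eqref{UD}. Apply Lemma \ref{osc}$(ii)$ with $Lr$ and $r_+$ in place of $r$ and $R$. By the choice of $A$ and $\epsilon$,
$$r\,r_+^{\beta-1}=r^{\beta+A\epsilon(1-\beta)}\le r^{b+2\epsilon},\qquad r_+\le r^{b+2\epsilon}.$$
Both terms are $o(c)$. So for small $r$ we obtain $\lambda(y,r_+)\ge r^{b+2\epsilon}\ge r_+^{b+\epsilon_+}$. The last inequality holds because $(1-A\epsilon)(b+4A\epsilon)\ge b+A\epsilon$. This proves \eqref{incl}.

Finally, let $v$ be as in $(iii)$. Put $\eta:=r^{b+2\epsilon}$ and $\phi:=(1-\eta)U+\eta v+c/2$. Since $\eta=o(c)$, we have $U<\phi<U+c$ for small $r$, uniformly in $v$. Thus $E\subset\{u<\phi\}\subset S_+$ by \eqref{incl}. As $\omega_\phi\ge\eta\,\omega_v$, inequality \eqref{comp} gives
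$$\eta^j\int_E\omega_u^{n-j}\wedge\omega_v^j\le\int_{\{u<\phi\}}\omega_u^{n-j}\wedge\omega_\phi^j\le\mu(S_+).\qedhere$$
\end{proof}

\section{Analytic discs partly attached to $K$ and optimality}\label{sec4}

We now prove Theorems \ref{thm3} and \ref{thm4}$(ii)$. The solutions will be envelopes of explicit obstacles. Their oscillation is easy to bound from below, and the main task is to bound their Monge-Amp\`ere measures from above.

\subsection{Half-attached discs and densities}

Let $\D$ be the unit disc and $\partial^+\D:=\{\zeta\in\partial\D:\Re\zeta\ge0\}$. Functions on $\partial\D$ are identified with their harmonic extensions, and $\|\cdot\|$ is the norm of $\Cc^{1,1/2}(\partial\D)$. Let $\mathcal T$ be the Hilbert transform, so that $-\mathcal TY+iY$ is holomorphic. By Privalov's theorem, $\mathcal T$ is bounded on $\Cc^{1,a}(\partial\D)$ for $0<a<1$, and harmonic extension maps this space continuously to $\Cc^1(\overline\D)$.

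After a linear change of coordinates and a dilation, a generic $\Cc^2$ submanifold is locally a graph
$$K=\{(z',x+iy)\in\C^{n-m}\times\C^m:\ y=h(z',x)\},$$
where the $\Cc^2$ norm of $h$ on the unit ball is as small as we wish. Put $\rho:=y-h(z',x)$. The following is a version of \cite[Prop. 2.5]{Vu1}. We give a short proof which requires only two derivatives and has uniform constants.

\begin{lemma}\label{disc}
There are $\epsilon_0,C>0$, depending only on $n$, with the following property. Suppose that $\|h\|_{\Cc^2}\le\epsilon_0$, $|z|<1/8$ and $0<\tau:=|\rho(z)|/\epsilon_0\le1/2$. Then there is an analytic disc $Q$ in the unit ball with
$$\|Q\|\le C,\qquad Q(\partial^+\D)\subset K,\qquad Q(1-\tau)=z.$$
\end{lemma}

\begin{proof}
Write $z=(z',x_0+iy_0)$ and $\zeta_0:=1-\tau$. Fix a smooth function $e\ge0$ on $\partial\D$ which vanishes on $\partial^+\D$ but not identically. The Poisson formula gives $e(\zeta_0)\gtrsim\tau$. Let $\mathcal A$ be the set of maps $\mathbf x:\partial\D\to\R^m$ with $\|\mathbf x\|\le1/4$ and $\mathbf x(\zeta_0)=x_0$. For $\mathbf x\in\mathcal A$, define on $\partial\D$
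$$Y_0:=h(z',\mathbf x),\qquad Y:=Y_0+\frac{y_0-Y_0(\zeta_0)}{e(\zeta_0)}\,e,\qquad\mathcal B(\mathbf x):=x_0-\mathcal TY+\mathcal TY(\zeta_0).$$
We have $\|Y_0\|\lesssim\epsilon_0$ and
$$|y_0-Y_0(\zeta_0)|\le|\rho(z)|+|h(z',\mathbf x(\zeta_0))-h(z',\mathbf x(1))|+|Y_0(1)-Y_0(\zeta_0)|\lesssim\epsilon_0\tau.$$
Hence $\|Y\|\lesssim\epsilon_0$, and $\mathcal B(\mathcal A)\subset\mathcal A$ if $\epsilon_0$ is small. The set $\mathcal A$ is convex and compact in $\Cc^{1,1/4}$. The map $\mathcal B$ is continuous for this topology, by interpolation between $\Cc^0$ and $\Cc^{1,1/2}$. By Schauder's theorem, the Bishop-type equation $\mathcal B(\mathbf x)=\mathbf x$ has a solution. The disc $Q:=(z',\mathbf x+iY)$ has the required properties.
\end{proof}

\begin{proposition}\label{density}
Let $K$ be a generic $\Cc^2$ submanifold of an open set $W\subset\C^n$, and let $K'\subset K$ be compact. There is $C>0$ with the following property. Let $v\le1$ be p.s.h. on $W$, let $\|w\|_{\Cc^2(W)}\le1$, and suppose that $v\le w$ on $K$. Then:

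$(i)$ $v\le w+C\dist(\cdot,K)$ on a fixed neighborhood of $K'$;

$(ii)$ if $v$ is locally bounded, then $(dd^cv)^n\le C\vol_K$ on $K'\cap\{v=w\}$.

\noindent
The same constant works for all submanifolds close enough to $K$ in the $\Cc^2$ topology.
\end{proposition}

\begin{proof}
The statement is local, so we work with a graph as above. Let $|z|<1/8$. If $\rho(z)=0$ or $|\rho(z)|>\epsilon_0/2$, then $(i)$ is clear at $z$. Otherwise, let $Q$ be the disc of Lemma \ref{disc}. On $\partial\D$ we have
$$v\circ Q\le w\circ Q+2(1-\Re\zeta).$$
The right-hand side is bounded in $\Cc^{1,1/2}(\partial\D)$, so its harmonic extension is uniformly Lipschitz. Since $v\circ Q$ is subharmonic,
$$v(z)\le w(Q(1))+O(\tau)=w(z)+O(|\rho(z)|).$$
This is $(i)$. It shows that, for suitable constants,
$$v+\Gamma|z|^2\le\Phi:=w+C\sum_j|\rho_j|+\Gamma|z|^2,$$
with equality on $K\cap\{v=w\}$. Now $(ii)$ follows from \eqref{contact} and Lemma \ref{lip}. If $K$ is open, $(i)$ is trivial and the same argument applies with no $\rho_j$.
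\end{proof}

For $K=X$ the idea of bounding an envelope's measure on its contact set is due to Berman \cite{Be}. For subsets of $\R^n$ it appears in Bedford and Taylor \cite{BT}.

\subsection{The obstacle}

We treat three situations together:
\begin{itemize}
\item[(A)] $K=X$, $0<s\le2$ and $l:=n$, for Theorem \ref{thm4}$(ii)$;
\item[(B)] $\dim_\R K=n$, $s=1$ and $l:=n$, for Theorem \ref{thm3}$(ii)$;
\item[(C)] $K$ has codimension $m$, $s=1$ and $l:=n-m+1$, for Theorem \ref{thm3}$(i)$.
\end{itemize}
Choose $\gamma$ and an integer $N$ with
\begin{equation}\label{choice}
s/(nq)<\gamma<\alpha\le1,\qquad2N(n\gamma-s/q)>2n+1.
\end{equation}

We use a coordinate ball with coordinates $z=(z',z'')\in\C^l\times\C^{n-l}$. Put
$$T_k:=\{|z''_1|=\dots=|z''_{n-l}|=k\}\quad(k=1,2),\qquad\tau(z''):=\frac{\log\max\{1,|z''_1|,\dots,|z''_{n-l}|\}}{\log2}-1.$$
When $l=n$, we agree that $T_1$ is a point, $T_2$ is empty and $\tau=-1$.

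Let $G$ be an $\omega$-p.s.h. function on $X$ which is smooth except for a logarithmic pole at the origin. Choose a potential $g$ of $\omega$ in the ball so large that $2-g<G$ near its boundary. After dilating the coordinates, we have $-g>G+1$ on $\Delta:=\{|z_1|<3,\dots,|z_n|<3\}$. For small $a>0$, the regularized maximum of $G$ and $a|z'|^{2N}+a\tau^+-g$ is a continuous $\omega$-p.s.h. function $v_0$ on $X$ with
$$v_0+g=a|z'|^{2N}+a\tau^+\quad\text{on }\Delta.$$
It is smooth if $l=n$. The dilation does not depend on $N$.

For a small constant $\eta>0$ and all large $j$, put
$$R_j:=4^{-j},\qquad t_j:=\eta R_j^{2N},\qquad\delta_j:=t_j^{1/\gamma},\qquad a_j:=(R_j,0,\dots,0)\in\C^l,$$
$$\Lambda_j(\zeta,z''):=\big(R_j+\delta_j\zeta_1,\ R_j\zeta_2/8,\ \dots,\ R_j\zeta_l/8,\ z''\big).$$
Let $\Omega:=\{|\zeta|<2\}\times\{\max_i|z''_i|<2\}$ and $K_j:=\Lambda_j^{-1}(K)\cap\Omega$. On $\Lambda_j(\Omega)$ we have $|z'-a_j|<R_j/4$, so these boxes are disjoint. In each of the three situations, we shall check below that $K_j$ converges in the $\Cc^2$ topology to $K_\infty\cap\Omega$, where $K_\infty$ is a generic submanifold satisfying
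\begin{equation}\label{Kinfty}
\{0\}\times T_1\subset K_\infty,\qquad K_j\subset\C^l\times T_1.
\end{equation}

Fix a smooth function $\chi(\zeta)$ with values in $[0,1]$, supported in $\{|\zeta|<1\}$ and equal to $1$ near $0$. Define
$$w:=v_0-t_j\,\chi\circ\Lambda_j^{-1}\ \text{ on }\Lambda_j(K_j),\qquad w:=v_0\ \text{ on the rest of }K.$$
Outside $K$, put $w:=v_0$ in (B) and $w:=+\infty$ in (C). Then $w$ is lower semi-continuous, and $w|_K$ is continuous. Let $u:=P(w)$.

By Lemma \ref{lip}, $K$ is not pluripolar, so $u$ is bounded. Applying Proposition \ref{density}$(i)$ to smooth majorants of $w|_K$, we see that the upper regularization of $u$ is below $w$. Hence $u$ is $\omega$-p.s.h., and $\omega_u^n$ is carried by $\{u=w\}$. This set is contained in
\begin{equation}\label{carrier}
\{u=w=v_0\}\cup\bigcup_jZ_j,\qquad Z_j:=\{u=w\}\cap\Lambda_j(K_j\cap\supp\chi).
\end{equation}

\begin{lemma}\label{notholder}
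If $\eta$ is small enough, then $u$ is not of class $\Cc^\alpha$.
\end{lemma}

\begin{proof}
Choose smooth functions $\xi_j(z')$ with values in $[0,1]$, equal to $1$ for $|z'-a_j|\le R_j/4$, supported in $\{|z'-a_j|<R_j/2\}$, and with second derivatives $O(R_j^{-2})$. Their supports are disjoint. Put
$$\ell_j:=\frac{\log\max\{|z_1-R_j|,\delta_j\}}{|\log\delta_j|},\qquad b_j:=\min\big\{0,\max\{\ell_j,-\xi_j,\tau\}\big\},$$
and extend $b_j$ by $0$ outside $\Delta$. We claim that $\phi:=v_0+\sum_jt_jb_j$ is $\omega$-p.s.h. Since $t_j\le a$, near $\supp b_j$ we have
$$v_0+g+t_jb_j=a|z'|^{2N}+\max\{t_j\ell_j,\ -t_j\xi_j,\ t_j\tau,\ a\tau\}.$$
The functions $\ell_j$ and $\tau$ are p.s.h. So is $a|z'|^{2N}-t_j\xi_j$ for small $\eta$, because $dd^c|z'|^{2N}\gtrsim R_j^{2N-2}dd^c|z'|^2$ on $\supp\xi_j$. The supports of the $b_j$ are disjoint and the series converges uniformly, so the claim follows.

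We have $\phi\le v_0$, and $b_j=-1$ on $\Lambda_j(K_j\cap\supp\chi)$. Hence $\phi\le w$, and so $\phi\le u$. By \eqref{Kinfty}, for large $j$ there is $x_j\in\Lambda_j(K_j\cap\{\chi=1\})$. Put $x_j':=x_j+(3\delta_j,0,\dots,0)$. Then
$$u(x_j)\le v_0(x_j)-t_j,\qquad u(x_j')\ge v_0(x_j')+t_j\ell_j(x_j')\ge v_0(x_j')-t_j+\frac{t_j\log2}{|\log\delta_j|}.$$
Since $v_0$ is Lipschitz on $\Delta$ and $t_j=\delta_j^\gamma$ with $\gamma<\alpha\le1$, the quotient $(u(x_j')-u(x_j))/\delta_j^\alpha$ tends to infinity.
\end{proof}

\begin{lemma}\label{Lp}
Let $\nu$ be a measure on $K$. Assume that, uniformly in $j$,
\begin{equation}\label{hyp}
u+g\lesssim t_j\ \text{ on }\Lambda_j(\Omega),\qquad(\Lambda_j)_*\vol_{K_j}\lesssim\delta_j^{-s}R_j^{-2n-1}\,\nu\ \text{ on }Z_j.
\end{equation}
Then the restriction of $\omega_u^n$ to $\bigcup_jZ_j$ has a density in $L^p(\nu)$.
\end{lemma}

\begin{proof}
The p.s.h. functions $t_j^{-1}(u+g)\circ\Lambda_j$ are uniformly bounded from above on $\Omega$. On $K_j$ they are at most
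$$a\,t_j^{-1}|z'|^{2N}\circ\Lambda_j-\chi,$$
with equality on $\Lambda_j^{-1}(Z_j)$. These majorants are bounded in $\Cc^2(\Omega)$. By Proposition \ref{density}$(ii)$, we get $\omega_u^n\lesssim t_j^n(\Lambda_j)_*\vol_{K_j}$ on $Z_j$. So $\omega_u^n$ has a density $f_j$ on $Z_j$ with
$$\|f_j\|_{L^1(\nu)}\lesssim t_j^n,\qquad\|f_j\|_{L^\infty(\nu)}\lesssim t_j^n\delta_j^{-s}R_j^{-2n-1}.$$
Using $t_j=\delta_j^\gamma$ and $\delta_j\le R_j^{2N}$, we deduce that
$$\|f_j\|_{L^p(\nu)}\le\|f_j\|_{L^1(\nu)}^{1/p}\|f_j\|_{L^\infty(\nu)}^{1/q}\lesssim\delta_j^{n\gamma-s/q}R_j^{-2n-1}\le R_j^{2N(n\gamma-s/q)-2n-1}.$$
These norms are summable by \eqref{choice}.
\end{proof}

In each situation it remains to check the convergence of $K_j$, to verify \eqref{hyp}, and to treat the first set in \eqref{carrier}.

\subsection{The case where $K=X$}

\begin{proof}[Proof of Theorem \ref{thm4}$(ii)$]
Here $K_j=\Omega$. Apply Lemma \ref{insert} to the p.s.h. function $\sum_{j\ge1}j^{-2}|z_1-R_j|^s$, which is of class $\Cc^s$. We obtain an $\omega$-p.s.h. function $\psi\in\Cc^s$, independent of $p$ and $\alpha$, such that $\nu:=\omega_\psi^n$ satisfies
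$$\nu\gtrsim\omega^n\ \text{ on }X,\qquad\nu\gtrsim j^{-2}\delta_j^{s-2}\omega^n\ \text{ on }\Lambda_j(\Omega).$$
The real Jacobian of $\Lambda_j$ is comparable to $\delta_j^2R_j^{2n-2}$. This gives the second inequality of \eqref{hyp}, and the first follows from $u\le v_0$. On $\{u=v_0\}$, inequality \eqref{contact} gives $\omega_u^n\le\omega_{v_0}^n\lesssim\nu$. By Lemma \ref{Lp}, $\omega_u^n$ has a density in $L^p(\nu)$, and Lemma \ref{notholder} concludes the proof.
\end{proof}

\subsection{The case where $K$ has dimension $n$}

\begin{proof}[Proof of Theorem \ref{thm3}$(ii)$]
Fix an integer $N'>2N/\gamma$. Since $K$ is generic of dimension $n$, the complexified Taylor polynomial of order $N'$ of a local parametrization of $K$ is a local biholomorphism. In the corresponding coordinates, $K=\{y=h(x)\}$, where $z=x+iy$ and $h$ vanishes to order $N'$ at $0$. We perform the above construction in these coordinates.

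Then $K_j$ is the graph over a part of $\R^n$ of a map whose $\Cc^2$ norm is $O(R_j^{N'}/\delta_j)$. This tends to $0$, because $\delta_j$ is comparable to $R_j^{2N/\gamma}$. So $K_\infty=\R^n$. Moreover,
$$(\Lambda_j)_*\vol_{K_j}\lesssim\delta_j^{-1}R_j^{1-n}\vol_K.$$
Together with $u\le v_0$, this gives \eqref{hyp} for $\nu=\vol_K$. On $\{u=v_0\}$ we have $\omega_u^n\le\omega_{v_0}^n\lesssim\omega^n$, as before. By Lemma \ref{Lp}, $\omega_u^n=f\vol_K+f_0\,\omega^n$, where $f\in L^p(K)$ has compact support and $f_0$ is bounded. Lemma \ref{notholder} concludes the proof.
\end{proof}

\subsection{The case where the measure is carried by $K$}

There is now no obstacle outside $K$, so the first inequality of \eqref{hyp} has to be deduced from the values of $u$ on $K$. A second component of $K$ makes this possible.

\begin{proof}[Proof of Theorem \ref{thm3}$(i)$]
Let $H\subset\{|z'|<1\}$ be a smooth compact real hypersurface of $\C^l$ which coincides with $\{\Im z_1=0\}$ near $0$. Put
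$$K:=H\times(T_1\cup T_2).$$
This is a smooth compact generic submanifold of codimension $1+n-l=m$. When $m=1$, we may instead take any hypersurface as in the statement, with coordinates in which it equals $\{\Im z_1=0\}$ near $0$. In both cases $v_0|_K$ is smooth, and for large $j$,
$$K_j=\big(\{\Im\zeta_1=0\}\times T_1\big)\cap\Omega,\qquad(\Lambda_j)_*\vol_{K_j}\lesssim\delta_j^{-1}R_j^{2-2l}\vol_K.$$

Let $z'$ be close to $0$ with $\Im z_1=0$. We claim that
$$u+g\le a|z'|^{2N}\quad\text{on }\{z'\}\times\{\max_i|z''_i|\le2\}.$$
If $m=1$, this follows from $u\le v_0$ on $K$. If $m\ge2$, the inequality holds on $\{z'\}\times T_2\subset K$, which is the distinguished boundary of this polydisc, so the maximum principle applies.

Now apply Proposition \ref{density}$(i)$ in the single variable $z_1$, with the other variables fixed. We obtain
$$u+g\le a|z'|^{2N}+C|\Im z_1|$$
for $z'$ near $0$ and $\max_i|z''_i|\le2$. On $\Lambda_j(\Omega)$ we have $|z'|\le2R_j$ and $|\Im z_1|\le2\delta_j\le2t_j$. Hence \eqref{hyp} holds with $\nu=\vol_K$.

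Finally, the first set in \eqref{carrier} is contained in $K$, where $u\le v_0$. By Proposition \ref{density}$(ii)$, we have $\omega_u^n\lesssim\vol_K$ on this set. Lemma \ref{Lp} shows that $\omega_u^n=f\vol_K$ with $f\in L^p(K)$, while $u\notin\Cc^\alpha$ by Lemma \ref{notholder}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The complex equilibrium measure of a symmetric convex set in $\R^n$}, Trans. Amer. Math. Soc. 294 (1986), 705--717.

\bibitem{Be} R. Berman, \emph{Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. 131 (2009), 1485--1524.

\bibitem{BD} R. Berman and J.-P. Demailly, \emph{Regularity of plurisubharmonic upper envelopes in big cohomology classes}, in Perspectives in analysis, geometry, and topology, Progr. Math. 296, Birkh\"auser, 2012, 39--66.

\bibitem{BK} Z. B{\l}ocki and S. Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007), 2089--2093.

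\bibitem{DDGHKZ} J.-P. Demailly, S. Dinew, V. Guedj, Pham Hoang Hiep, S. Ko{\l}odziej and A. Zeriahi, \emph{H\"older continuous solutions to Monge-Amp\`ere equations}, J. Eur. Math. Soc. 16 (2014), 619--647.

\bibitem{DN} T.-C. Dinh and V.-A. Nguyen, \emph{Characterization of Monge-Amp\`ere measures with H\"older continuous potentials}, J. Funct. Anal. 266 (2014), 67--84.

\bibitem{GKZ} V. Guedj, S. Ko{\l}odziej and A. Zeriahi, \emph{H\"older continuous solutions to Monge-Amp\`ere equations}, Bull. Lond. Math. Soc. 40 (2008), 1070--1080.

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem{Hi} Pham Hoang Hiep, \emph{H\"older continuity of solutions to the Monge-Amp\`ere equations on compact K\"ahler manifolds}, Ann. Inst. Fourier 60 (2010), 1857--1869.

\bibitem{Ki} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978), 137--148.

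\bibitem{Ko} S. Ko{\l}odziej, \emph{H\"older continuity of solutions to the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds}, Math. Ann. 342 (2008), 379--386.

\bibitem{Pl} S. Pli\'s, \emph{A counterexample to the regularity of the degenerate complex Monge-Amp\`ere equation}, Ann. Polon. Math. 86 (2005), 171--175.

\bibitem{SZ} A. Sadullaev and A. Zeriahi, \emph{H\"older regularity of generic manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 16 (2016), 369--382.

\bibitem{Vu1} D.-V. Vu, \emph{Equidistribution rate for Fekete points on some real manifolds}, Amer. J. Math. 140 (2018), 1311--1355.

\bibitem{Vu2} D.-V. Vu, \emph{Complex Monge-Amp\`ere equation for measures supported on real submanifolds}, Math. Ann. 372 (2018), 321--367.

\end{thebibliography}

\end{document}
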